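# Adaptive Discretization for Fair Division: EF1 Allocations from Polylogarithmically Many Queries

Claude

*Autonomous unpublished manuscript*

## Abstract

Indivisible goods cannot always be divided without envy, but they can be divided so that any envy disappears once a single good is removed (EF1). We study how much the agents must be asked in order to find such a division. For up to three agents, a number of queries polylogarithmic in the number of goods $m$ is known to suffice. Oh, Procaccia and Suksompong left the case of more agents open, even for additive valuations. To our knowledge, the best general bound has remained linear in $m$.

We show that polylogarithmically many queries suffice for any number of agents. Our deterministic algorithm, StableZooming, finds an EF1 allocation among $n$ agents with arbitrary monotone valuations using $O(n^4\log^2 m)$ value queries, in time polynomial in $n$ and $\log m$. It arranges the goods on lines, divides each line into cells, and evaluates a cell only at its endpoints. A cell is refined when a stable matching computed from these coarse evaluations falls in or next to it.

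The algorithm also gives polylogarithmic bounds for comparison queries, for communication, and for approximately envy-free cake cutting with monotone valuations.

## 1 Introduction

Fair division asks how to share goods among agents who value them differently. When the goods are indivisible, some envy is unavoidable, as two agents and one good already show. The standard relaxation is *envy-freeness up to one good*, or EF1 (Budish, 2011): an agent may prefer another agent's bundle, but not after some single good is taken out of it. EF1 allocations exist for all monotone valuations, and the envy-cycle algorithm of Lipton et al. (2004) finds one.

That algorithm hands out the $m$ goods one at a time and consults all $n$ agents after each step, so it makes on the order of $nm$ queries. Oh, Procaccia and Suksompong (2021) asked whether this effort is necessary. They showed that $O(\log m)$ queries suffice for two monotone agents or three additive agents, and that $O(\log^2 m)$ suffice for three monotone agents. Their algorithms adapt cake-cutting procedures that are specific to two or three agents. Whether a polylogarithmic bound holds for more agents was left open. We call this the *EF1 query problem*.

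To see the difficulty, start with two agents. Put the goods in a row, locate by binary search the point where the first agent's preference switches from the right part to the left part, and let the second agent choose. With more agents there are several boundaries, and the correct place for each depends on all the others. Nothing limits the value of a single good, so moving one boundary by one position may force another to move by thousands. A solution that looks right on a coarse grid can be far from every true solution.

Our starting point is an idea that Ho, Slivkins and Vaughan (2014) developed for learning contracts in crowdsourcing markets. They too had to search a large space without a Lipschitz condition, and they showed that monotonicity can take its place. Whatever happens inside a cell of the space is trapped between the observations at its two extreme corners, the *anchors*. Their algorithm evaluates anchors, selects a cell on the basis of those evaluations, and refines only cells that it selects. We apply this scheme to sequences of goods, where the value of a prefix is trapped between the values of a shorter and a longer prefix.

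One part of their method does not transfer. They select the cell with the best optimistic estimate, whereas EF1 has no objective to estimate. We select cells through a stable matching instead. Place the goods on $n$ lines and match the agents to prefixes of distinct lines. The agent-optimal stable matching is EF1 and uses up an entire line. It is also unique, and it can be verified from three prefixes per line. We show that these last two facts force every round of refinement to split a cell that the true matching needs. The search therefore ends after $O(n\log m)$ rounds. We then redistribute the unused goods among the lines and repeat.

The result is an algorithm with $O(n^4\log^2 m)$ queries for all monotone valuations. This answers the EF1 query problem affirmatively, with a bound that is also polynomial in $n$. The known lower bound is of order $\log m$, and we do not determine whether the second logarithm is necessary.

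**Related work.** Besides adaptive discretization, we use three known ideas. The stable matching and its description by cycles come from two-sided matching theory (Gale and Shapley, 1962; Crawford and Knoer, 1981; Irving and Leather, 1986). Repeatedly computing a partial envy-free division in which one piece stays whole is a technique from cake cutting (Aziz and Mackenzie, 2016; Segal-Halevi et al., 2016). Our progress argument is modeled on the proof that short certificates yield shallow decision trees (Blum and Impagliazzo, 1987; Tardos, 1989). Section 8 gives details. All proofs below are self-contained.

## 2 Our setting: the EF1 query problem

**Goods and valuations.** There are $n\ge 2$ agents and a set of goods $M=\{1,\dots,m\}$. A *bundle* is a subset of $M$. Agent $i$ has a valuation $v_i:2^M\to\mathbb R$, which is *monotone*: $v_i(S)\le v_i(T)$ whenever $S\subseteq T$.

**Fairness.** A *partial allocation* gives the agents disjoint bundles $A_1,\dots,A_n$. It is an *allocation* if the bundles cover $M$. It is *EF1* if for all agents $i,k$ with $A_k\neq\emptyset$ there is a good $g\in A_k$ such that
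$$v_i(A_i)\ \ge\ v_i(A_k\setminus\{g\}).$$

**Queries.** The algorithm knows only $n$ and $m$. A *value query* names an agent $i$ and a bundle $S$, and returns $v_i(S)$. A *comparison query* names an agent $i$ and bundles $S,T$, and returns whether $v_i(S)\ge v_i(T)$. The goal is to output an EF1 allocation after few queries.

**Notation.** We assume $m\ge n$, since otherwise it suffices to give each agent at most one good. Throughout, $h=\lceil\log_2 m\rceil$.

### 2.1 Discussion

**Assumptions.** Monotonicity is our only assumption. Valuations need not be additive or submodular, and neither the values nor the marginal values need be bounded.

**Describing bundles.** An arbitrary bundle takes $m$ bits to write down. The bundles we use are unions of few intervals of $M$ and are passed to the oracle in that form, so a running time far below $m$ is meaningful. A query, or a comparison of two returned values, counts as one step.

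**Comparison to bandit problems.** Answers here are exact, so no confidence bounds are needed. On the other hand, a small numerical error cannot be traded for a small loss. An allocation is either EF1 or not, and the discretization must reach single goods wherever they matter.

## 3 Our algorithm: StableZooming

We first describe the space that the algorithm searches, the point it looks for, and the way the space is discretized.

### 3.1 Discretization of the allocation space

**Lines and options.** A *line* is a sequence of distinct goods. Fix disjoint nonempty lines $L_1,\dots,L_n$ of lengths $\ell_1,\dots,\ell_n$. An *option* is a pair $(j,x)$ with $0\le x\le \ell_j$, and $x$ is its *level*. The option stands for $L_j[x]$, the first $x$ goods of line $j$.

A *profile* gives each agent $i$ a strict total order $\succ_i$ on the options such that $(j,x+1)\succ_i(j,x)$ for all $j$ and all $x<\ell_j$. Two profiles *agree* on a set of options if each agent orders that set in the same way in both.

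In the *true profile*, agent $i$ orders the options lexicographically by the triple
$$\big(v_i(L_j[x]),\ x,\ j\big),$$
preferring larger triples. This is a profile because $v_i$ is monotone.

**Stable outcomes.** A *ticket* on a line is a pair $(x,i)$ consisting of a level and an agent. Tickets on the same line are ordered lexicographically. An *outcome* $\mu$ assigns to each line $j$ a ticket $\mu_j=(x_j,i_j)$, where the agents $i_1,\dots,i_n$ are distinct. We say that agent $i_j$ *holds* line $j$ and option $(j,x_j)$.

Given a profile, ticket $(y,i)$ on line $j$ is *wanted* under $\mu$ if agent $i$ strictly prefers $(j,y)$ to the option she holds. The outcome is *stable* if, on every line $j$, every wanted ticket is larger than $\mu_j$. In particular, nobody wants another agent's prefix with its last good removed. This is the link to EF1.

**Tight outcomes.** A stable outcome defines a directed graph on the lines, its *pointer graph*. If line $j$ has a wanted ticket, take the smallest one, $(y,i)$, and draw an arc from $j$ to the line that agent $i$ holds. A line without a wanted ticket has no outgoing arc. An outcome is *tight* if it is stable and its pointer graph has no directed cycle. Loops count as cycles.

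The *window* of an outcome is the set of options within one level of it:
$$W(\mu)=\{(j,y):\ 0\le y\le \ell_j,\ |y-x_j|\le 1\}.$$

The following lemma contains everything we need about these notions. It is proved in Section 3.3.

**Lemma 3.1.** *Fix the lines and any profile.*

- *(a) There is exactly one tight outcome $\mu$. It satisfies $\mu_j\ge\nu_j$ for every stable outcome $\nu$ and every line $j$.*
- *(b) In the tight outcome, $x_j=\ell_j$ for some line $j$.*
- *(c) If $\mu$ is tight, then it is also tight for every other profile that agrees with the given one on $W(\mu)$.*

**Anchors and cells.** The algorithm maintains a set $K$ of options called *anchors*, which always contains $(j,0)$ and $(j,\ell_j)$ for every $j$. Each agent is asked for her value of each anchor.

If $p$ and $q$ are consecutive anchor levels on line $j$ and $q-p\ge2$, then $\{(j,x):p<x<q\}$ is a *cell*. To *bisect* this cell is to add the anchor $(j,\lfloor (p+q)/2\rfloor)$.

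**The coarse profile.** By monotonicity, every option in a cell ranks between the two anchors that bound the cell. We use the lower anchor as a stand-in. For an option $a=(j,x)$, let $\lfloor a\rfloor_K$ be the highest anchor on line $j$ whose level is at most $x$. In the *coarse profile for $K$*, agent $i$ prefers $a$ to $b$ if

- she prefers $\lfloor a\rfloor_K$ to $\lfloor b\rfloor_K$ in the true profile, or
- $\lfloor a\rfloor_K=\lfloor b\rfloor_K$ and $a$ has the higher level.

This is a strict total order that increases along each line, so it is a profile. It is determined by the answers at the anchors, and it agrees with the true profile on $K$.

### 3.2 Description of the algorithm

The algorithm keeps $n$ sequences $B_1,\dots,B_n$ of goods already placed and a pool $R$ of the other goods. It works in *phases*. A phase appends an equal share of the pool to each sequence and searches for the true tight outcome on the resulting lines. The goods beyond that outcome go back to the pool. The search proceeds in *rounds*, governed by two rules.

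**Selection rule.** Compute the tight outcome $\mu$ of the coarse profile, and select the cells that meet $W(\mu)$. This takes no queries.

**Zooming rule.** Bisect every selected cell. If there is none, then $W(\mu)\subseteq K$ and the phase ends.

**Last goods.** Once fewer than $n$ goods remain, we hand them out by the method of Lipton et al. (2004). Agent $i$ *envies* agent $k$ if $v_i(A_k)>v_i(A_i)$. While there is a cycle of envy, each agent on it takes the bundle she envies on that cycle. When no cycle is left, some agent is envied by nobody, and she receives one good from the pool. This is repeated until the pool is empty.

**Algorithm 1: StableZooming**

```
B_1, ..., B_n ← empty sequences;  R ← M.
While |R| ≥ n:                                          // a phase
    Sort R and split it into consecutive parts R_1, ..., R_n,
        each with at least ⌊|R|/n⌋ goods.
    L_j ← B_j followed by R_j, for each j.
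    K ← { (j,0), (j,ℓ_j) : j = 1, ..., n }.
    Repeat:                                             // a round
        Ask every agent for her value of every new anchor.
        μ ← the tight outcome of the coarse profile for K.
        If W(μ) ⊆ K, leave the inner loop.
        Bisect every cell that meets W(μ).
    B_j ← L_j[x_j] for each j, where μ_j = (x_j, i_j).
    R ← the goods that are in no B_j.
Give B_j to agent i_j for each j, and hand out the last goods.
```

### 3.3 Proof of Lemma 3.1 (tight outcomes)

To *rotate* a cycle of the pointer graph is to give each line on the cycle its smallest wanted ticket.

**Claim 3.2.** *A stable outcome exists. Rotating a cycle of a stable outcome gives a stable outcome, in which the tickets on the cycle are larger and the other tickets are unchanged.*

*Proof.* Let agents $1,\dots,n$ in turn take their favorite level-$0$ option among the lines not yet taken. A ticket smaller than $(0,i_j)$ on line $j$ has the form $(0,i)$ with $i<i_j$. Agent $i$ passed over line $j$ when it was available, so this ticket is not wanted. Hence the outcome is stable.

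In a rotation, each line on the cycle receives the agent who held the next line on the cycle. So the agents remain distinct. Each of these agents strictly improves, and the other agents keep their options. Therefore any ticket that is wanted afterwards was wanted before.

This gives stability on the lines off the cycle. On a line of the cycle, the new ticket was the smallest wanted one. It exceeds the old ticket by stability, and it is no longer wanted. All tickets that are still wanted are therefore larger than it. ∎

**Claim 3.3.** *If $\mu$ is tight and $\nu$ is stable, then $\nu_j\le\mu_j$ for every line $j$.*

*Proof.* Let $J=\{j:\nu_j>\mu_j\}$. Let $I$ be the set of agents who strictly prefer their option in $\nu$ to their option in $\mu$.

Suppose that $i\in I$ holds line $j$ in $\nu$. Then $\nu_j$ is wanted under $\mu$, so $j\in J$ by the stability of $\mu$. Thus $|I|\le|J|$.

Suppose that $j\in J$ and that agent $i$ holds line $j$ in $\mu$. By the stability of $\nu$, the ticket $\mu_j$ is not wanted under $\nu$. Agent $i$ holds different options in the two outcomes, since otherwise $\nu_j=\mu_j$. Hence $i\in I$, and so $|J|\le|I|$.

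It follows that, in both outcomes, the lines of $J$ are held exactly by the agents of $I$.

Now fix $j\in J$. The ticket $\nu_j$ belongs to an agent of $I$, so it is wanted under $\mu$. Let $(y,i)\le\nu_j$ be the smallest ticket on line $j$ that is wanted under $\mu$. We claim that $i\in I$.

- If $(y,i)=\nu_j$, we have just seen this.
- If $(y,i)<\nu_j$, then $(y,i)$ is not wanted under $\nu$. So agent $i$ likes her option in $\nu$ at least as much as $(j,y)$, which she strictly prefers to her option in $\mu$.

In the pointer graph of $\mu$, every line of $J$ therefore has an arc to a line of $J$. Since this graph has no cycle, $J$ is empty. ∎

We can now finish the proof of Lemma 3.1.

*Part (a).* Start from a stable outcome and rotate cycles for as long as there are any. Tickets only increase, so the process stops, and it stops at a tight outcome. Claim 3.3 gives both the inequality and uniqueness.

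*Part (b).* An acyclic graph has a vertex $j$ with no outgoing arc. If $x_j<\ell_j$, then $(x_j+1,i_j)$ would be a wanted ticket on line $j$. Hence $x_j=\ell_j$.

*Part (c).* Consider any profile. If a ticket $(y,i)$ with $y<x_j$ is wanted on line $j$, then so is $(x_j-1,i)$. So stability can be checked at levels $x_j-1$ and $x_j$ alone.

If $\mu$ is stable, the smallest wanted ticket on line $j$, when there is one, has level $x_j$ or $x_j+1$. This is because $(x_j+1,i_j)$ is wanted whenever level $x_j+1$ exists.

Whether a ticket at one of these three levels is wanted depends on a comparison between two options of $W(\mu)$. So the profile's restriction to $W(\mu)$ determines both stability and the pointer graph. ∎

## 4 Query bounds and discussion

**The main result.** The following theorem is proved in Section 6.

**Theorem 4.1.** *For any $n\ge 2$ agents with monotone valuations over $m\ge n$ goods, StableZooming outputs an EF1 allocation after at most*
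$$6\,n^4\lceil\log_2 m\rceil^2$$
*value queries. It is deterministic and runs in time polynomial in $n$ and $\log m$. Every bundle that it queries or outputs is a union of $O(n^2\log m)$ intervals of $M$.*

**Remark.** The search within a phase works for any profile. It may be read as a unit-demand market in which line $j$ is an item and level $x$ is a discount on its price. One phase then finds the buyer-optimal stable outcome for arbitrary preferences that are monotone in price. The time is polynomial in $n$ and in the logarithm of the number of prices.

**Corollary: comparisons and communication.** The algorithm uses the answers only to compare bundles for one agent at a time. The agents therefore never need to report numbers.

**Corollary 4.2.** *For monotone valuations, an EF1 allocation can be found deterministically with $O\big(n^4\log^2 m\cdot\log(n\log m)\big)$ comparison queries. The same number of bits suffices for a deterministic protocol in which each agent knows only her own valuation and all messages are broadcast.*

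### 4.1 Comparison to prior work

**Non-adaptive discretization.** One could group the goods into $k$ equal blocks in advance and run the envy-cycle algorithm on the blocks. This takes $O(nk)$ queries, but only guarantees envy-freeness up to $\lceil m/k\rceil$ goods. If any block contains two goods, then EF1 fails when these are the only two goods that anyone values. So fixed blocks give no saving.

**Known bounds.** The table lists value-query bounds for EF1. The first three rows are due to Oh et al. (2021).

| Agents | Valuations | Previous bound | Theorem 4.1 |
|---|---|---|---|
| $2$ | monotone | $O(\log m)$ | $O(\log^2 m)$ |
| $3$ | additive | $O(\log m)$ | $O(\log^2 m)$ |
| $3$ | monotone | $O(\log^2 m)$ | $O(\log^2 m)$ |
| any $n$ | additive or monotone | $O(nm)$ | $O(n^4\log^2 m)$ |

The specialized algorithms remain better in the first two rows. For every fixed $n$, our dependence on $m$ equals the one previously known for three monotone agents.

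## 5 A special case: identical valuations

Suppose that every agent values a bundle by its size. The levels of a stable outcome then differ by at most one, so the tight outcome cuts every line at about the length of the shortest. A rotation raises each level by at most one. Reaching the tight outcome from level $0$ by rotations thus takes at least $\lfloor m/n\rfloor$ steps in the first phase. Even on this simple instance, the classical procedure is linear in $m$, and the saving has to come from the discretization.

Identical valuations also show that some dependence on $m$ is unavoidable. The following bound is essentially that of Oh et al. (2021).

**Lemma 5.1.** *A deterministic algorithm that always outputs an EF1 allocation needs at least $\log_2(m/n)$ value queries in the worst case, even for identical additive valuations.*

*Proof.* Two goods will have value $1$ and the rest will have value $0$. An adversary keeps a set $S$ of candidates, initially $M$. On a query for bundle $T$, it replaces $S$ by the larger of $S\cap T$ and $S\setminus T$, and answers $2$ or $0$ accordingly. Any two goods of $S$ are consistent with all answers so far.

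After fewer than $\log_2(m/n)$ queries we have $|S|>n$, so some output bundle contains two goods of $S$. Make these the valuable goods. Every other agent then has value $0$ and envies that bundle even after one good is removed. ∎

## 6 Proof of the main query bound (Theorem 4.1)

We first show that a phase finds the true tight outcome after few rounds. We then show that few phases are needed, and finally we bound the running time.

### 6.1 Analysis of a single phase

Fix a phase, and let $\mu^*$ be the tight outcome of the true profile on its lines. The algorithm does not know $\mu^*$, and the coarse outcome may be far from it on most lines. The next claim shows that the zooming rule makes progress toward $\mu^*$ anyway.

**Claim 6.1.** *Let $K$ be a set of anchors, and let $\mu$ be the tight outcome of the coarse profile for $K$.*

- *(a) If $W(\mu)\subseteq K$, then $\mu=\mu^*$.*
- *(b) Otherwise, some cell meets both $W(\mu)$ and $W(\mu^*)$.*

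*Proof.* In case (a), the coarse and true profiles agree on $W(\mu)$. By Lemma 3.1(c), $\mu$ is tight for the true profile. By uniqueness, $\mu=\mu^*$.

For (b), suppose that no cell meets both windows. Let
$$K'=K\cup W(\mu^*),$$
and consider the coarse profile for $K'$. We show that both $\mu^*$ and $\mu$ are tight for it.

First, this profile agrees with the true profile on $K'$, and hence on $W(\mu^*)$. By Lemma 3.1(c), $\mu^*$ is tight for it.

Second, let $a\in W(\mu)$. Either $a\in K$, or $a$ lies in a cell of $K$ that contains no option of $W(\mu^*)$. In both cases $\lfloor a\rfloor_{K'}=\lfloor a\rfloor_K$. So the coarse profiles for $K$ and $K'$ agree on $W(\mu)$. By Lemma 3.1(c), $\mu$ is tight for the coarse profile for $K'$.

Lemma 3.1(a) now gives $\mu=\mu^*$. But $W(\mu)$ contains an option outside $K$, and the cell of that option meets both windows. This is a contradiction. ∎

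**Lemma 6.2.** *A phase ends with $\mu=\mu^*$ after at most $2nh+1$ rounds. It uses at most $5n^2h$ anchors and at most $5n^3h$ value queries.*

*Proof.* Define the *depth* of a cell as the number of bisections that produced it from its whole line. The two anchors bounding a cell of depth $d$ on line $j$ are at distance at most $\lceil \ell_j/2^d\rceil$. This distance is at least $2$, so $2^d<\ell_j\le m$. Hence $d\in\{0,\dots,h-1\}$.

Two distinct cells of the same depth on one line are separated by an endpoint. So at most two of them meet any three consecutive levels. Consequently, at most $2nh$ of the cells that can ever arise meet $W(\mu^*)$.

By Claim 6.1(b), every round except the last bisects one of these cells. No cell is bisected twice, so there are at most $2nh$ such rounds. By Claim 6.1(a), the last round has $\mu=\mu^*$.

A window meets at most two current cells on each line, so a round adds at most $2n$ anchors. In total,
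$$|K|\ \le\ 2n+2n\cdot 2nh\ \le\ 5n^2h .$$
Each anchor costs $n$ queries. ∎

### 6.2 Analysis across phases

**Claim 6.3.** *At the end of every phase, giving $B_j$ to agent $i_j$ for each $j$ is an EF1 partial allocation.*

*Proof.* By Lemma 6.2, the outcome $\mu$ is stable for the true profile. Fix an agent $i$ and a line $j$ with $x_j\ge1$. The ticket $(x_j-1,i)$ is smaller than $\mu_j$, so it is not wanted. Agent $i$ therefore values her own bundle at least as much as $L_j[x_j-1]$, which is $B_j$ without its last good. ∎

**Claim 6.4.** *No phase removes a good from any $B_j$. A phase that starts with $r$ goods in the pool ends with at most $r-\lfloor r/n\rfloor$.*

*Proof.* The first statement is trivial in the first phase. In a later phase, let $\nu$ be the final outcome of the previous phase. Its level on line $j$ is $|B_j|$.

The stability of $\nu$ involves only options $(j,y)$ with $y\le|B_j|$. These options stand for the same bundles on the old and the new lines, so the true profile orders them in the same way. Hence $\nu$ is stable on the new lines. By Lemma 3.1(a), the level of $\mu^*$ on each line $j$ is at least $|B_j|$.

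By Lemma 3.1(b), some line $j$ is used in full. All of $R_j$ then leaves the pool, and no good enters it. ∎

**Number of phases.** Let $s=|R|-n+1$, so that the outer loop continues exactly while $s\ge1$. Since $\lfloor |R|/n\rfloor\ge s/n$, Claim 6.4 shows that each phase multiplies $s$ by at most $1-1/n$. Initially $s\le m$, and
$$m(1-1/n)^{nh}\ <\ m\,e^{-h}\ <\ 1 .$$
So there are at most $nh$ phases.

**The last goods.** By Claim 6.3, the final step starts from an EF1 partial allocation. Both of its operations preserve EF1:

- Resolving a cycle of envy keeps the same collection of bundles and makes nobody worse off.
- If a good is added to a bundle that nobody envies, then removing that good removes any new envy.

Resolving a cycle strictly decreases the number of envious pairs, so at most $n^2$ cycles are resolved before each good is placed. The step needs $n^2$ queries to evaluate the initial bundles, and $n$ more for each of fewer than $n$ goods.

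The output is therefore an EF1 allocation. By Lemma 6.2, the total number of queries is at most
$$nh\cdot 5n^3h+2n^2\ \le\ 6n^4h^2 .$$

### 6.3 Running time

The selection rule computes a tight outcome on lines that may be very long. This can be done quickly because the coarse profile is flat inside each cell.

**Claim 6.5.** *The tight outcome of the coarse profile for $K$ can be computed in time polynomial in $n$, $|K|$ and $\log m$.*

*Proof.* Start from the level-$0$ stable outcome of Claim 3.2. Repeat the following for as long as one of the two steps applies.

1. *Jump.* If some line $j$ has $p<x_j<q-1$ for consecutive anchor levels $p,q$, raise $x_j$ to $q-1$ and keep the same agent.
2. *Rotate.* Otherwise, if the pointer graph has a cycle, rotate it.

Rotations preserve stability by Claim 3.2. To see that a jump does too, consider an agent $i\ne i_j$. She does not want $(p,i)$ on line $j$, because $p<x_j$. She holds an option on another line, and in the coarse profile that option compares with each of $(j,p),\dots,(j,q-1)$ in the same way. So she wants no ticket on line $j$ of level at most $q-1$. Agent $i_j$ improves, and on line $j$ she now wants only levels above $q-1$. Thus the outcome remains stable, and the procedure can only stop at the tight outcome.

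A jump ends one level below an anchor. A rotation happens only when every level is at an anchor or one below an anchor, and it raises each level by at most one. So every step increases the ticket of some line to one whose level is within one of an anchor. There are at most $3n|K|$ such tickets over all lines, and no ticket ever decreases. Hence there are at most $3n|K|$ steps. By the proof of Lemma 3.1(c), each step needs only comparisons within the current window. ∎

It remains to represent the bundles. Maintain a partition of $M$ into intervals such that $R$ and every $B_j$ are concatenations of whole intervals. A phase creates at most $n-1$ new breakpoints when it splits the pool, and at most $n$ when it cuts the lines. Over $nh$ phases this gives $O(n^2h)$ intervals. A queried prefix cuts at most one further interval, and the last goods add $O(n)$.

All operations on lines, pools and bundles therefore take time polynomial in $n$ and $\log m$. Together with Lemma 6.2 and Claim 6.5, this completes the proof of Theorem 4.1. ∎

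*Proof of Corollary 4.2.* A phase needs only each agent's true order on $K$. Two comparison queries determine the order of two options, including the case of equal values. Inserting a new anchor by binary search thus costs $O(\log|K|)=O(\log(n\log m))$ queries per agent. The bundles in the final step are kept sorted in the same way.

For the protocol, each query is a function of the earlier answers. So it suffices for the queried agent to broadcast her one-bit answer. ∎

## 7 Application to cake cutting

**Some background.** In cake cutting, the resource is the interval $[0,1)$, and a *piece* is a finite union of half-open intervals. Each agent has a monotone valuation on pieces, accessed by value queries. We make the usual Lipschitz assumption: for a known $\Lambda$,
$$v_i(S\cup T)\ \le\ v_i(S)+\Lambda\cdot\mathrm{length}(T).$$
A partition of the cake into pieces $A_1,\dots,A_n$ is *$\varepsilon$-envy-free* if $v_i(A_i)\ge v_i(A_k)-\varepsilon$ for all $i,k$.

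**Our result.**

**Theorem 7.1.** *For any $n$ agents with monotone $\Lambda$-Lipschitz valuations and any $0<\varepsilon\le\Lambda/2$, an $\varepsilon$-envy-free partition of the whole cake can be found with $O(n^4\log^2(\Lambda/\varepsilon))$ value queries. The running time is polynomial in $n$ and $\log(\Lambda/\varepsilon)$.*

*Proof.* Treat $m=\lceil\Lambda/\varepsilon\rceil$ slices of equal length as indivisible goods, and compute an EF1 allocation of them. This needs no queries if $m<n$, and otherwise we use Theorem 4.1. Removing one slice lowers any value by at most $\Lambda/m\le\varepsilon$, so the allocation is $\varepsilon$-envy-free. ∎

**Comparison with known bounds.** For monotone valuations and general $n$, the envy-cycle algorithm needs a number of queries linear in $1/\varepsilon$. Polylogarithmic bounds were known for three agents (Deng et al., 2012) and four agents (Hollender and Rubinstein, 2023). Those two algorithms give each agent a single interval, which ours does not.

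## 8 Related work

**Queries and communication in fair division.** The closest work is Oh et al. (2021). Beyond three agents, their sublinear bounds concern restricted classes of valuations. They also show that the stronger notion EFX requires linearly many queries, so Theorem 4.1 cannot extend to it.

Bu et al. (2024) study comparison queries for a constant number of additive agents. They obtain logarithmic bounds for relaxations of proportionality, and for EF1 in special cases such as identical valuations. Feige (2025) studies the communication needed for fair allocation. Connected EF1 allocations of a row of goods exist for any number of monotone agents (Bilò et al., 2022; Igarashi, 2023), but the general proof uses Sperner's lemma.

A separate literature uses value queries to maximize welfare when the agents' rankings are given (Amanatidis et al., 2019; see arXiv:2612.16854 for recent logarithmic bounds). We are given no rankings.

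**Cake cutting.** Our outer loop resembles the repeated partial divisions of Aziz and Mackenzie (2016) and Segal-Halevi et al. (2016). Those protocols rely on additivity, under which a union of envy-free divisions is envy-free. For monotone valuations this fails. We instead extend the existing bundles along lines and recompute who holds each one.

**Two-sided matching.** Outcomes on lines are matchings with salaries in the sense of Crawford and Knoer (1981). They are a discrete version of the markets of Demange and Gale (1985). The cycles of the pointer graph are the rotations of Irving and Leather (1986), also known as stable improvement cycles (Erdil and Ergin, 2008). Lemma 3.1 adapts this classical theory, and we claim no novelty for it.

The usual salary-adjustment process moves one level at a time. Alaei et al. (2016) compute equilibria for general utilities by a recursion that is exponential in the number of agents. What we add is a search whose cost is polynomial in the number of agents and logarithmic in the number of levels.

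**Adaptive discretization.** Zooming was introduced for Lipschitz bandits by Kleinberg et al. (2008). From Ho et al. (2014) we take the version that needs no metric, in which cells are evaluated at their extreme corners and monotonicity controls the interior. Castiglioni et al. (2026) also use adaptive refinement under monotonicity, to learn multivariate distribution functions.

In Ho et al., progress follows from optimism and a bound on a cell's numerical width. Here it follows from uniqueness. Claim 6.1 is a version of the fact that certificates for different answers must overlap (Blum and Impagliazzo, 1987; Tardos, 1989), with a shared cell in the role of a shared input bit.

## 9 Conclusions

An EF1 allocation can be found with a number of queries polynomial in the number of agents and polylogarithmic in the number of goods, assuming only monotonicity. The algorithm combines adaptive discretization with a target that is unique and locally verifiable. Several questions remain.

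1. For fixed $n$, the query complexity lies between order $\log m$ and order $\log^2 m$. Our second logarithm arises because each phase is solved exactly. We do not know whether it can be removed, even for additive valuations.

2. The factor $n^4$ is probably not optimal. A round bisects up to $2n$ cells, while Claim 6.1 guarantees only that one of them is useful.

3. We have treated goods and allowed disconnected bundles. Chores, mixtures of goods and chores, and connected bundles are natural next cases.

4. The proof of Claim 6.1 uses only monotonicity, uniqueness and local verification. Other equilibrium problems with these three properties may admit similar searches.
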